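\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,typearea,hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defini}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Af}{\mathbb A_f}\newcommand{\oQ}{\overline{\QQ}}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}
\newcommand{\bB}{\mathbf B}\newcommand{\bT}{\mathbf T}
\newcommand{\bM}{\mathbf M}\newcommand{\bN}{\mathbf N}
\newcommand{\Fg}{\mathfrak g}\newcommand{\Fh}{\mathfrak h}
\newcommand{\Fw}{\mathfrak w}\newcommand{\Fs}{\mathfrak s}
\newcommand{\cA}{\mathcal A}\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}\newcommand{\cE}{\mathcal E}
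\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\Prob}{Prob}

\title[Transcendence on arbitrary Shimura varieties]{An analytic subgroup
theorem for Shimura varieties of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove transcendence theorems at all algebraic points of all Shimura
varieties, including those of types $E_6$, $E_7$ and mixed type $D$, which are
not known to carry motives. First, a point of a Hermitian symmetric domain which
is defined over a CM field and has algebraic image is special. Second, the
analogue of the Hermite--Lindemann theorem holds: the ratio of the periods at two
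distinct algebraic points is transcendental. In particular, de Rham--Betti
classes in the adjoint representation are Hodge classes.

Both results follow from a hyperbolic analytic subgroup theorem for subgroups of
sufficiently large dimension. Its proof uses no abelian variety. It runs Baker's
method on the Shimura variety itself, along a Hecke orbit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Prologue and motivation}
We regard $\oQ$ as a subfield of $\CC$. By the Hermite--Lindemann theorem, a leaf
of the foliation $\mathrm dy=y\,\mathrm dz$ of $\CC\times\CC^*$ contains at most
one algebraic point. By Schneider's theorem, $\tau$ and $j(\tau)$ are both
algebraic only if $\tau$ is imaginary quadratic. Both are instances of
W\"ustholz's Analytic Subgroup Theorem \cite{Wu}.

Gao, Ullmo and Yafaev \cite{GUY} asked for a theory of this kind on Shimura
varieties. They compared an arithmetic and a geometric $\oQ$-structure at a
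special point, and conjectured a hyperbolic counterpart of W\"ustholz's theorem
for every Shimura variety.

The known results in this direction use a modular interpretation. Cohen \cite{Co}
and Shiga--Wolfart \cite{SW} extended Schneider's theorem to Siegel spaces by
applying \cite{Wu} to the abelian variety which a point parametrizes.
Ullmo--Yafaev \cite{UY} deduced it for Shimura varieties of abelian type. This
month OpenAI \cite{OAI} announced that the periods of a motive of geometric
origin have transcendence degree equal to the dimension of its Mumford--Tate
group. (We know this work through the accounts \cite{Xi,Wa}, and we do not use
it.) That result answers the question of \cite{GUY} on quadratic relations between
CM periods, and it contains the abelian type cases of Theorems
\ref{ThmSchneider} and \ref{ThmHL} below.

There remain the Shimura varieties which are not of abelian type, namely those
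with a factor of type $E_6$, $E_7$, or mixed or trialitarian type $D$ \cite{De}.
The same statements are expected for them; see \cite{UY,KUY}. But their Hodge
structures are not known to come from geometry, so the results above do not
apply. We know of no earlier transcendence theorem for their periods which holds
at every algebraic point. This article proves such theorems.

\subsection{Periods at an algebraic point}\label{SubsectionPeriods}
Let $(\bG,X)$ be a connected Shimura datum with $\bG$ adjoint, and put
$\Fg=\Lie\bG$. Let $X^\vee$ be the compact dual and let
$u\colon X\to\Gamma\backslash X$ be the uniformization, where $\Gamma$ is a neat
congruence subgroup. We call $x\in X$ \emph{algebraic} if $u(x)$ is a $\oQ$-point.
We say that $x$ is \emph{defined over} a field $E\subseteq\CC$ if its Hodge
filtration on $\Fg_\CC$ is. Special points are algebraic and are defined over CM
fields. Our first result is the converse.

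\begin{teo}\label{ThmSchneider}
An algebraic point of $X$ which is defined over a CM field is special.
\end{teo}

In the setting of \cite{GUY}, let $\mathcal D\subseteq\mathfrak m^+\subseteq\Fg_\CC$
be the Harish-Chandra realization centred at a special point $o$. The theorem
shows that $u(z)$ is transcendental for every non-special
$z\in\mathcal D\cap(\Fg\otimes E)$ with $E$ a CM field, for instance a cyclotomic
field.

Next we extend the bi-$\oQ$-structure of \cite{GUY} to all algebraic points. Let
$P\subseteq\bG_{\oQ}$ be the stabilizer of $o\in X^\vee$, and put
\[
\Omega=\{g\in\bG(\CC): go\in X\}.
\]
Then $\Gamma\backslash\Omega$ is a $P$-torsor over $\Gamma\backslash X$ with a
canonical model over $\oQ$; see \S\ref{SubsectionModels}.

\begin{defini}
Let $x\in X$ be algebraic. A \textbf{period} of $x$ is an element $g_x\in\Omega$
such that $g_xo=x$ and $\Gamma g_x$ is a $\oQ$-point of $\Gamma\backslash\Omega$.
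A vector or a subspace of $\Fg_\CC$ is \textbf{arithmetic at $x$} if it is
rational for the $\oQ$-structure $\Ad(g_x)\Fg_{\oQ}$.
\end{defini}

The period is unique up to right multiplication by $P(\oQ)$. At $x=o$, the two
structures $\Ad(g_o)\Fg_{\oQ}$ and $\Fg_{\oQ}$ induce on $T_oX$ the arithmetic and
the geometric structures of \cite{GUY}. In the Siegel case, $g_x$ is the full
matrix of periods and quasi-periods, up to a scalar. The next theorem implies that
a horizontal leaf of the standard principal bundle contains at most one algebraic
point.

\begin{teo}\label{ThmHL}
Assume that $\bG$ is $\QQ$-simple, and let $x\ne y$ be algebraic points of $X$.
Then the projection of $g_x^{-1}g_y$ to each simple factor of $\bG_\CC$ is
transcendental.
\end{teo}

\begin{cor}\label{CorHL}
Let $\bG$ be arbitrary and let $x,y\in X$ be algebraic.
\begin{enumerate}
\item[(i)] The projection of $g_x$ to each simple factor of $\bG_\CC$ is
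transcendental.
\item[(ii)] If $g_y\in\gamma g_x\bG(\oQ)$ with $\gamma\in\bG(\QQ)^+$, then
$y=\gamma x$. Thus the period determines the Hecke orbit.
\item[(iii)] A rational vector of $\Fg$ which is arithmetic at $x$ is a Hodge
class at $x$.
\end{enumerate}
\end{cor}

\subsection{The hyperbolic analytic subgroup theorem}
One form of W\"ustholz's theorem says that a logarithm of an algebraic point which
lies in a proper $\oQ$-subspace lies in the Lie algebra of a proper algebraic
subgroup. In our version, the logarithm becomes a rational subgroup $\bH$ and
algebraic subgroups become weakly special subdomains.

\begin{defini}
A connected semisimple, almost $\QQ$-simple subgroup $\bH\subseteq\bG$ is
\textbf{large} if $\dim\bH$ exceeds the number of positive roots of $\bG_\CC$.
\end{defini}

\begin{teo}\label{ThmMain}
Let $x\in X$ be algebraic and let $\bH\subseteq\bG$ be large. Assume that
$\Lie\bH$ is contained in a Lie subalgebra $\Fw\subsetneq\Fg_\CC$ which is
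arithmetic at $x$. Then there are a Shimura subdatum $(\bM,X_\bM)$ with
$x\in X_\bM$, a connected semisimple normal $\QQ$-subgroup $\bN$ of $\bM$, and an
element $p\in\bG(\CC)$ fixing $x$, such that
\[
p\,\bH(\CC)x\ \subseteq\ \bN(\CC)x\ \subsetneq\ X^\vee .
\]
\end{teo}

For example, if $\bG$ is $\QQ$-simple and $x$ is Hodge generic, then no such $\Fw$
exists.

The hypotheses that $\bH$ is large and that $\Fw$ is a subalgebra are essential to
our proof. For this reason we do not obtain the Analytic Subspace Conjecture of
\cite{GUY}. Nor do we obtain Theorem~\ref{ThmSchneider} for points defined over an
arbitrary number field.

Here is the idea. The domain $X$ is bounded, so an auxiliary function cannot be
made small by enlarging a disc. We use the density of Hecke points instead. These
have small height but very large degree, and Liouville's inequality is useless
unless a substantial share of their Galois conjugates can be controlled too.
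Largeness provides Galois-stable sets of Hecke points, of height $O(k)$, in which a
typical point has at least a constant times $k^r$ neighbours on its own
$\bH$-leaf. Here $r$ is the number of primes used, and we may choose it freely.
Using these neighbours at one set of primes, we extrapolate at a second set of
primes. We then exchange the two sets and continue indefinitely. No multiplicity
estimate is needed.

Trading multiplicity for new points is Baker's device \cite{Ba}. Modular
correspondences were used in a transcendence proof by Barr\'e-Sirieix, Diaz,
Gramain and Philibert \cite{BDGP}. We derive equidistribution from a spectral gap
as in \cite{COU}, and our Schwarz lemma localizes a convexity argument of
Berndtsson \cite{Be}. According to \cite{Wa}, small sets of Galois conjugates of
level structures are also exploited in \cite{OAI}.

\subsection{Organization of the article}
In \S\ref{SectionFrames} we describe the variety on which the auxiliary function
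lives, and bound the heights of its Hecke points. The sets of Hecke points are
constructed in \S\ref{SectionHecke}, and the Schwarz lemma is proved in
\S\ref{SectionSchwarz}. The extrapolation occupies \S\ref{SectionExtra}. We prove
Theorem~\ref{ThmMain} in \S\ref{SectionProof} and deduce the other results in
\S\ref{SectionConsequences}.

\section{The variety of frames}\label{SectionFrames}
This section collects the arithmetic and geometric facts that we need about
$\Gamma\backslash\Omega$.

\subsection{Canonical models}\label{SubsectionModels}
Let $K=\prod K_\ell$ be a neat compact open subgroup of $\bG(\Af)$. Put
\begin{gather*}
S=\bG(\QQ)^+\backslash X\times\bG(\Af)/K,\qquad
U=\bG(\QQ)^+\backslash\Omega\times\bG(\Af)/K,\\
\cP=\bG(\QQ)^+\backslash X\times\bG(\CC)\times\bG(\Af)/K .
\end{gather*}
Here $\cP$ is the standard principal bundle. The map $[g,a]\mapsto[go,g,a]$
identifies $U$ with the fibre over $o$ of the map $\cP\to X^\vee$,
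$[x,g,a]\mapsto g^{-1}x$.

By \cite[Chapters II and III]{Mi}, the towers $S$ and $\cP$, the right action of
$\bG(\Af)$, the flat connection and the map $\cP\to X^\vee$ are defined over a
number field $L$ which does not depend on $K$. These models are functorial in the
Shimura datum. We take $o$ to be an $L$-point, so that the tower $U$ is defined
over $L$ as well. The connection form restricts on $U$ to $g^{-1}\mathrm dg$. Hence
each $\xi\in\Fg_L$, viewed as a left-invariant vector field on $\Omega$, descends
to an algebraic vector field on $U$ defined over $L$.

Fix an algebraic point $x$ and a period $g=g_x$. Enlarge $L$ so that
$[g,1]\in U(L)$. The fibre of the tower over this point is a $K$-torsor. So there
is a continuous homomorphism $\rho\colon\Gal(\oQ/L)\to K$ such that
\begin{equation}\label{EqGalois}
\sigma[g,a]=[g,\rho(\sigma)a]\qquad\text{for all }a\in\bG(\Af).
\end{equation}
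We call the points $[g,a]$ \emph{Hecke points}. Nothing is assumed about the size
of the image of $\rho$.

\subsection{Heights of Hecke points}
Let $I$ be a finite set of primes at which $\bG$ is split and $K_\ell=\bG(\ZZ_\ell)$
for a Chevalley model. For $a\in G_I:=\prod_{\ell\in I}\bG(\QQ_\ell)$, put
\[
|a|=1+\sum_{\ell\in I}\log\|\Ad a_\ell\|_\ell .
\]
Let $n=\dim\bG$. Fix $\xi_1,\dots,\xi_s\in\Fg_L$ and write
$\xi^\alpha=\xi_1^{\alpha_1}\cdots\xi_s^{\alpha_s}$. The height of a tuple means its
absolute logarithmic affine Weil height.

\begin{prop}\label{PropHeight}
After enlarging $L$, there is a locally closed immersion $\Phi=(\Phi_i)$ of $U$
into an affine space over $L$ with the following properties. The characteristic
functions of the geometric components of $U$ are among the $\Phi_i$. For
$a\in G_I$ and $T\ge2$, with $|\alpha|\le T$ and $|\beta|\le(n+1)T$:
\begin{enumerate}
\item[(i)] the tuple of all the $\xi^\alpha\Phi^\beta([g,a])$ has height
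$O(T(|a|+\log T))$;
\item[(ii)] $\log|\xi^\alpha\Phi^\beta([g',a])|\le O(T(|a|+\log T))$, uniformly for
$g'$ in a given compact subset of $\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cV$ be the filtered flat bundle on $S$ attached to $\Fg$. A point $w=[g',a]$
of $U$ gives a frame $\iota_w=\Ad(g')$ of $\cV$. Take a smooth projective toroidal
compactification $\bar S$ with normal crossing boundary, whose components we may
assume defined over $L$. We use three facts from \cite[Prop.~3.4]{Mu} and
\cite{Ha}.
\begin{itemize}
\item The canonical extension $\bar\cV$ is Deligne's extension with nilpotent
residues.
\item The Kodaira--Spencer map identifies $T_{\bar S}(-\log)$ with $\bar\cV/F^0$.
\item The line bundle $\omega=\det F^1\bar\cV$ is the pullback of an ample line
bundle on the Baily--Borel compactification.
\end{itemize}
The closure $\bar U$ of $U$ in the frame bundle of $\bar\cV$ is a $P$-torsor over
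$\bar S$. By the second fact, the $\xi_i$ extend to regular vector fields on
$\bar U$. By the third, for large $c$ the sections of $\omega^c$ embed $S$, and
those of $\bar\cV\otimes\omega^c$ generate this bundle over $S$. The coordinates of
these sections in the frame $\iota$ are regular functions on $\bar U$. Together
with the characteristic functions, they give the immersion $\Phi$.

Below, $(c_v)$ denotes a family of constants $\ge1$, indexed by the places of $L$
and almost all equal to $1$. Fix an adelic metric on $\bar\cV$ and put
$\|w\|_v=\max(1,\|\iota_w\|_v,\|\iota_w^{-1}\|_v)$.

A Hecke correspondence $p_1,p_2\colon S'\to S$ carries a flat isomorphism
$p_1^*\cV\simeq p_2^*\cV$ which matches the frames of corresponding points of $U$.
Choose a normal crossing compactification of $S'$ to which $p_1$ and $p_2$ extend.
Both pullbacks of $\bar\cV$ are Deligne's extension, so the isomorphism extends.
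Therefore $\|w'\|_v\le c_v\|w\|_v$ whenever $w$ and $w'$ correspond. By the Cartan
decomposition, $a$ is a product of $O(|a|)$ elements taken from finitely many
fixed double cosets of $K$. It follows that
\begin{equation}\label{EqFrame}
\|[g,a]\|_v\le c_v^{|a|}
\end{equation}
at every place above $v$. The same bound holds for the complex points $[g',a]$ with
$g'$ in a compact set.

Cover $\bar S$ by finitely many affine charts which trivialize $\bar\cV$. Since
$\bar S$ is projective, every $v$-adic point lies in a chart in which its
coordinates are bounded by $c_v$ \cite[\S2.6]{BG}. Over a chart, the coordinate ring
of $\bar U$ is generated by these coordinates and the entries of $\iota^{\pm1}$, and
the $\xi_i$ are derivations of it. Put $D=|\alpha|+|\beta|$. By the Leibniz rule,
$\xi^\alpha\Phi^\beta$ is a polynomial of degree $O(D)$ in the generators. Its
coefficients are bounded by $c_v^D$ at the finite places, and by
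$c_v^D(D+1)^{|\alpha|}$ at the infinite places. Now \eqref{EqFrame} gives (i) and (ii).
\end{proof}

\subsection{Zariski closures of leaves}
We use the Ax--Schanuel theorem for principal bundles \cite[Thm.~1.1]{BT},
\cite[Thm.~A]{BCFN}. It reads as follows. Let $W$ be an irreducible subvariety of
a component $\Gamma\backslash(X\times\bG(\CC))$ of $\cP$. Let $\mathcal Z$ be an
irreducible analytic germ in the intersection of $W$ with the horizontal leaf
$X\times\{1\}$. If $\dim W-\dim\mathcal Z<\dim\bG$, then the projection of
$\mathcal Z$ to $X$ lies in a proper weakly special subdomain.

\begin{lem}\label{LemAS}
Let $H'\subseteq\bG_\CC$ be a connected algebraic subgroup and let $g'\in\Omega$.
Suppose that the germ of $g'H'$ at $g'$ is not Zariski dense in
$\Gamma\backslash\Omega$. Then the germ of $g'H'o$ at $g'o$ lies in a proper weakly
special subdomain of $X$.
\end{lem}

\begin{proof}
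Let $Z$ be the Zariski closure of the first germ, and let $P'=(P\cap H')^\circ$.
Both $Z$ and $g'H'$ are stable under the right action of $P'$. The morphism
$Z\times g'H'\to\cP$, $(w,b)\mapsto wb^{-1}$, is invariant under the diagonal
action of $P'$. So the closure $W$ of its image has dimension at most
$\dim Z+\dim H'-\dim P'$. Moreover $W$ contains the points $[bo,1]$ with
$b\in g'H'$ close to $g'$. They form a germ $\mathcal Z$ of dimension
$\dim H'-\dim P'$. Thus $\dim W-\dim\mathcal Z\le\dim Z<\dim\bG$.
\end{proof}

\section{Hecke points along the leaves}\label{SectionHecke}
In this section we construct Galois-stable sets of Hecke points which contain many
well distributed points on a typical $\bH$-leaf. This is the only place where
largeness is used.

\subsection{Notation}\label{SubsectionNotation}
Let $\bH$ be large, with Lie algebra $\Fh$ and dimension $d$. We replace $\bH$ by
its simply connected cover, which acts on $\bG$ by left multiplication. Since
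$\bH(\RR)$ is connected, $\bH(\QQ)$ maps to $\bG(\QQ)^+$. Fix a compact open subgroup
$K'=\prod K'_\ell$ of $\bH(\Af)$ which maps into $K$. Normalize the Haar measures so
that each $K'_\ell$ and the space $\cY=\bH(\QQ)\backslash\bH(\mathbb A)$ have mass
one.

We use property $(\tau)$, whose proof was completed by Clozel \cite{Cl}, in the
following form; see \cite[\S3]{GMO} and \cite[\S4]{EMMV}.
\begin{quote}
$(\tau)$ There is $q<\infty$, depending only on $\bH$, with the following
property. For each finite set $I'$ of primes at which $\bH$ is split, there is
$\Xi\in L^q(\prod_{\ell\in I'}\bH(\QQ_\ell))$ such that
$|\langle b\cdot f,f\rangle|\le\Xi(b)\|f\|_2^2$ for all $f\in L^2(\cY)$ of mean zero
which are fixed by $\prod_{\ell\in I'}K'_\ell$.
\end{quote}

Fix an integer $r\ge q(60d+10)$. Choose disjoint sets $I_0$ and $I_1$, each
consisting of $r$ primes at which $\bG$ and $\bH$ are split and
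$K_\ell=\bG(\ZZ_\ell)$. Put $I=I_0\cup I_1$. For $e\in\{0,1\}$, write $G_e$, $H_e$,
$K_e$, $K'_e$ for the products over $I_e$ of the local groups.

Enlarge $L$ so that the image of $\rho$ in $K_\ell$ is a pro-$\ell$ group for each
$\ell\in I$. The image of $\rho$ in $G_I$ is then pro-nilpotent. It is therefore a
product $\cG_0\times\cG_1$ with $\cG_e\subseteq K_e$. Implied constants may depend on
all these choices.

\subsection{Sets with long intersections with the orbits}
For a compact, left $K'_e$-invariant set $\Sigma\subseteq G_e$ and $a\in\Sigma$, put
\[
V_\Sigma(a)=\vol\{h\in H_e: ha\in\Sigma\}.
\]
This is a number of cosets $K'_eh$. We have $V_\Sigma(ha)=V_\Sigma(a)$ whenever
$ha\in\Sigma$.

\begin{lem}\label{LemRich}
For each large integer $k$ there is a non-empty compact $K_e$-bi-invariant set
$\Sigma\subseteq G_e$ such that $|a|=O(k)$ and $V_\Sigma(a)\ge k^r$ for all
$a\in\Sigma$.
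\end{lem}

\begin{proof}
By taking products, it suffices to obtain $V_\Sigma\ge k$ at a single prime $\ell$.
Let $\bB=\bT\bB_u$ be a split Borel subgroup of $\bG$ over $\ZZ_\ell$. Since $\bH$ is
large, the Lie algebra
\[
\Fs_\kappa=\Lie\bB\cap\Ad(\kappa^{-1})\Fh
\]
is non-zero for every $\kappa\in\bG$. Its projection to $\Lie\bT$ is the Lie algebra
of a subtorus, and it depends algebraically on $\kappa$ on a dense open set. There
are only countably many subtori, so this subtorus is a fixed $\bT_0$ for general
$\kappa$. There are two cases.
\begin{enumerate}
\item[(a)] For general $\kappa$ we have $\Fs_\kappa\cap\Lie\bB_u\ne0$. Let $\lambda$ be
the trivial cocharacter.
\item[(b)] For general $\kappa$, $\Fs_\kappa$ is the Lie algebra of a torus which
projects isomorphically onto $\bT_0\neq1$. Let $\lambda$ be a non-trivial
cocharacter of $\bT_0$, and let $\lambda_\kappa$ be its lift to this torus.
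Replacing $\lambda$ by a fixed multiple, we may assume that
$\kappa\lambda_\kappa\kappa^{-1}$ lifts to the simply connected group $\bH$.
\end{enumerate}
Let $\nu$ be a cocharacter of $\bT$ which is negative on the roots of $\bB_u$. For a
large constant integer $M$, put
\[
t_j=\lambda(\ell)^j\nu(\ell)^{Mk},\qquad \Sigma=\bigcup_{j=0}^kK_\ell t_jK_\ell .
\]
Let $a\in\kappa t_jK_\ell$ with $\kappa\in K_\ell$. This coset is unchanged by a small
change of $\kappa$, so we may assume that $\kappa$ is general.

\smallskip
\noindent\textbf{Claim.} There are $k$ elements $b\in\bB(\QQ_\ell)$, lying in distinct
cosets $K_\ell b$, such that $\kappa b\kappa^{-1}$ comes from $\bH(\QQ_\ell)$, such that
$|b|=O(k)$ independently of $M$ and $\kappa$, and such that the $\bT$-component of $b$
lies in $\lambda(\ell)^{i-j}\bT(\ZZ_\ell)$ for some $0\le i\le k$.
\smallskip

Grant the claim, and write $b=\tau b_u$ with $\tau\in\bT$ and $b_u\in\bB_u$. Then
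$|b_u|=O(k)$. So $t_j^{-1}b_ut_j\in K_\ell$ if $M$ is large enough. Hence
$bt_j\in t_iK_\ell$ and $\kappa b\kappa^{-1}a\in\Sigma$. This gives $V_\Sigma(a)\ge k$.

To prove the claim, suppose first that we are in case (b) and that
$\eta_0=\mathrm d\lambda_\kappa(1)$ satisfies $\|\ad\eta_0\|\le\ell^k$. Take
$b=\lambda_\kappa(\ell)^{i-j}$ for $0\le i\le k$. The projectors onto the weight
spaces of $\lambda_\kappa$ are fixed polynomials in $\ad\eta_0$, so $|b|=O(k)$. The
cosets are distinct, because every non-zero power of $\Ad\lambda_\kappa(\ell)$ has a
non-integral eigenvalue.

Otherwise $\Fs_\kappa$ contains a $\QQ_\ell$-vector $\eta$ such that $\|\ad\eta\|=1$
and all eigenvalues of $\ad\eta$ have absolute value at most $\ell^{-k}$. Indeed we
can take a nilpotent vector in case (a), and a multiple of $\eta_0$ in case (b).
Take $b=\exp(z\eta)$ with $z\in\QQ_\ell$ and $|z|_\ell\le\ell^{k-2}$. Then
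$\kappa b\kappa^{-1}$ comes from $\bH(\QQ_\ell)$, and the $\bT$-component of $b$ is
integral. The matrix $z\ad\eta$ is triangular, with diagonal entries of absolute
value at most $\ell^{-2}$. So the exponential series gives
$\|\Ad b\|=O(\max(1,|z|_\ell)^n)$. Conversely, if $b\in K_\ell$, then the logarithmic
series gives $|z|_\ell=O(1)$. These elements therefore lie in at least
$\ell^{k-O(1)}\ge k$ distinct cosets.
\end{proof}

We need such sets inside the part of the Hecke orbit that the extrapolation can
reach. Let $\Delta_e\subseteq G_e$ be the group generated by $\cG_e$ and the image of
$H_e$. Let $J_e$ be its closure, and put $J_e^0=J_e\cap K_e$. The group $J_e$ is
topologically generated by compact subgroups, so it is unimodular.

Fix a finite symmetric subset of $H_e$ which generates $H_e$ together with $K'_e$.
Join $J_e^0j$ to $J_e^0hj$ for all $j\in J_e$ and all $h$ in this subset. This makes
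$J^0_e\backslash J_e$ a connected graph. By the Cartan decomposition of $H_e$, the
distance from $J_e^0j$ to $J_e^0hj$ is $O(|h|)$ for every $h\in H_e$.

\begin{prop}\label{PropRich}
For each large $k$ there are non-empty compact open subsets
$R\subseteq A$ of $J_e$ such that:
\begin{enumerate}
\item[(i)] $A$ is a union of cosets $J_e^0j$ at distance $O(k^3)$ from $J_e^0$, and
$|j|=O(k)$ on $A$;
\item[(ii)] $R$ is left $K'_e$-invariant and $V_R\ge k^r$ on $R$;
\item[(iii)] $\vol(A\smallsetminus R)=O(1/k)\vol(A)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\Sigma$ as in Lemma~\ref{LemRich}, choose $a_0\in\Sigma$, and put
$\Sigma^*=J_e\cap\Sigma a_0^{-1}$. On $\Sigma^*$ we have $|j|=O(k)$ and
$V_{\Sigma^*}\ge k^r$. This set is a union of at most $\exp(O(k))$ cosets $J_e^0j$,
and it contains $J_e^0$.

If $j$ and $hj$ both lie in $\Sigma^*$, then $|h|=O(k)$. So their cosets are at
distance at most $ck$, for some constant $c$. Let $B_i$ be the union of the cosets
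in $\Sigma^*$ at distance at most $ick$ from $J^0_e$. Since
$\vol B_{k^2}\le\exp(O(k))\vol B_0$, there is $i<k^2$ with
$\vol B_{i+1}\le(1+O(1/k))\vol B_i$. Take $A=B_{i+1}$ and
$R=\{j\in A:V_A(j)\ge k^r\}$. Then $R\supseteq B_i$, and $V_R=V_A$ on $R$.
\end{proof}

\subsection{Equidistribution}\label{SubsectionEqui}
Let $R\subseteq J_e$ be as in Proposition~\ref{PropRich}, and put $e'=1-e$. Fix a
compact open subgroup $J^1\subseteq J_{e'}$, an element $h\in H_{e'}$, and a compact
set $Q\subseteq\bH(\RR)$. For $j\in J_{e'}$, give
\[
\cA=R\times J^1j\times\prod_{\ell\notin I}K_\ell\ \subseteq\ \bG(\Af)
\]
the product of the normalized Haar measures.

Let $K''$ be obtained from $K'$ by replacing $K'_{e'}$ with an open subgroup which
maps into $J^1$. For $a\in\cA$, let $\varphi_a$ be the uniform probability density
on the compact open set $\{b\in H_eK'':ba\in\cA\}$ of $\bH(\Af)$. For a Borel set
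$E\subseteq Q$ and a bounded function $f$ on $h\cA$, we define a random variable on
$\cY\times\cA$ by
\[
N^h_E(f)(y,a)=\sum_{\gamma\in\bH(\QQ)}
\mathbf 1_E\bigl((\gamma y_\infty)^{-1}\bigr)\,
\varphi_a(h^{-1}\gamma y_f)\,f(\gamma y_fa).
\]
It is a weighted count of Hecke points on a random piece of leaf. Indeed, put
$z_0=(\gamma y_\infty)^{-1}$ and $a'=\gamma y_fa$. Then for $z\in\bH(\CC)$ with
$zg\in\Omega$,
\begin{equation}\label{EqLeaf}
[y_\infty z_0zg,\,y_fa]=[zg,a'].
\end{equation}

\begin{lem}\label{LemEqui}
The expectation of $N^h_E(f)$ is $\vol(E)$ times the mean of $f$ on $h\cA$. The
variance of $N_E^h(1)$ is $O(k^{-r/q})$, uniformly in $j$ and $E$.
\end{lem}

\begin{proof}
By unfolding, the mean over $y$ is $\vol(E)\int\varphi_a(b)f(hba)\,\mathrm db$. It
remains to see that $ba$ is uniformly distributed in $\cA$ if $a$ is, and if $b$ has
density $\varphi_a$. This is clear away from $I_e$. At $I_e$, the substitution
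$a'=ba$ and the equality $V_R(a')=V_R(a)$ give
\[
\int_R\int_{H_e}\frac{\mathbf 1_R(ba)}{V_R(a)}f(ba)\,\mathrm db\,\mathrm da
=\int_Rf(a')\int_{H_e}\frac{\mathbf 1_R(b^{-1}a')}{V_R(a')}\,\mathrm db\,\mathrm da'
=\int_Rf .
\]

For the variance, put
\[
\Theta(y)=\frac1{\vol K''}\sum_{\gamma\in\bH(\QQ)}
\mathbf 1_E\bigl((\gamma y_\infty)^{-1}\bigr)\mathbf 1_{hK''}(\gamma y_f).
\]
This function on $\cY$ is right $K''$-invariant, has mean $\vol(E)$, and is bounded
independently of $E$. Since $\varphi_a$ is left $K''$-invariant, we have
$N_E^h(1)(y,a)=\int\Theta(yb^{-1})\varphi_a(b)\,\mathrm db$. Only the component of $b$
in $H_e$ matters here. Its density $\varphi$ is uniform on a set of volume at least
$k^r$. For each $a$, property $(\tau)$ and H\"older's inequality bound the variance
in $y$ by
\[
\|\Theta\|_2^2\iint\Xi(b'b^{-1})\varphi(b)\varphi(b')\,\mathrm db\,\mathrm db'
\le\|\Theta\|_2^2\,\|\Xi\|_q\,k^{-r/q}.\qedhere
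\]
\end{proof}

\section{A Schwarz lemma for real points}\label{SectionSchwarz}
We need a Schwarz lemma which depends only on the number of separated real zeros.
Let $D(c)\subseteq\CC^d$ be the closed polydisc of radius $c$.

\begin{lem}\label{LemSchwarz}
Let $0<\delta\le1/8$. Let $f$ be holomorphic on a neighbourhood of $D(8)$. Suppose
that $f$ vanishes to order at least $\tau$ at $m$ points of $[-1,1]^d$ whose mutual
distances are at least $\delta$. Then
\[
\sup_{D(2)}|f|\le\exp(-c_d\,\tau m\delta^{d-1})\sup_{D(8)}|f|,
\]
where $c_d>0$ depends only on $d$.
\end{lem}

\begin{proof}
We may assume that $\sup_{D(8)}|f|=1$. Put $v=\log|f|$, and let $-M$ be its maximum
on $D(2)$.

Let $v_1\le0$ be subharmonic on the disc of radius $8$ in $\CC$. The Riesz
representation and Harnack's inequality give
$\int_{-3}^3|v_1(x+iy)|\,\mathrm dx=O(|v_1(w)|)$ for $|y|\le1$ and $|w|\le2$. Start
from a point of $D(2)$ where $v=-M$, and apply this to one variable after another.
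We obtain
\begin{equation}\label{EqSlices}
\int_{[-3,3]^d}|v(x+iy)|\,\mathrm dx=O(M)\qquad\text{for }y\in[-1,1]^d .
\end{equation}

Let $\chi\ge0$ be smooth, supported in $[-3,3]^d$ and equal to $1$ on $[-2,2]^d$. Put
$\psi(y)=\int\chi(x)v(x+iy)\,\mathrm dx$. For each real unit vector $e$,
plurisubharmonicity gives $(e\cdot\nabla_x)^2v+(e\cdot\nabla_y)^2v\ge0$. Integrating
by parts and using \eqref{EqSlices}, we get $(e\cdot\nabla)^2\psi\ge-O(M)$ in the
sense of distributions. So, for a suitable constant $C$, the function
$\psi+CM|y|^2$ agrees almost everywhere with a convex function of size $O(M)$.
Hence $|\nabla\psi|=O(M)$ on $[-\frac12,\frac12]^d$.

Let $\chi_\delta(y)$ be a cutoff which equals $1$ for $|y|\le\delta$, is supported in
$|y|\le2\delta$, and has gradient $O(1/\delta)$. Then
\[
\int\chi(x)\chi_\delta(y)\,\Delta v
=\int\chi_\delta\,(\Delta_x\chi)\,v-\int\nabla\chi_\delta\cdot\nabla\psi
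=O(M\delta^{d-1}).
\]
By Lelong's inequality, the positive measure $\Delta v$ has mass
$\gg\tau\delta^{2d-2}$ in the ball of radius $\delta/2$ around each given zero. These
balls are disjoint. Therefore $m\tau\delta^{2d-2}=O(M\delta^{d-1})$.
\end{proof}

\section{Extrapolation along a Hecke orbit}\label{SectionExtra}
We now assume the hypotheses of Theorem~\ref{ThmMain}, and keep the notation of
\S\ref{SectionHecke}. We construct a single regular function on $U$ which is
extremely small along the leaves through Hecke points of arbitrarily high level.

\subsection{The auxiliary function}
Let $\xi_1,\dots,\xi_s\in\Fg_{\oQ}$ be a basis of $\Ad(g^{-1})\Fw$, so that $s\le n-1$.
We take the field $L$ of the previous sections large enough to define it. For a
regular function $F$ on $U$ defined over $L$, put $F_\alpha=\xi^\alpha F$ and
\[
\ord(a)=\inf\{|\alpha|:F_\alpha([g,a])\ne0\}.
\]
By \eqref{EqGalois}, $\ord$ is invariant under left multiplication by
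$\cG_0\times\cG_1$.

Since $\Fw$ is a subalgebra, the $\xi_i$ define a foliation, and $\ord(a)$ is the
order of $F$ along the leaf through $[g,a]$. Since $\Fh\subseteq\Fw$, this leaf
contains $[zg,a]$ for $z\in\bH(\CC)$ close to $1$. Hence
\begin{equation}\label{EqOrder}
z\mapsto F_\alpha([zg,a])\ \text{ vanishes to order at least }\ord(a)-|\alpha|
\text{ at }z=1 .
\end{equation}

Let $k_0$ be a large integer and put $k_i=2^ik_0$. In this section no implied
constant depends on $k_0$. Let $R_i\subseteq A_i\subseteq J_e$ be given by
Proposition~\ref{PropRich} for $k=k_i$ and $e\equiv i\bmod 2$. We view
$A_i\times A_{i+1}$ as a subset of $G_I$.

The Hecke points $[g,a]$ with $a\in A_0\times A_1$ form a finite Galois-stable set.
Let $T$ be twice its cardinality. Then $\log T=O(k_0)$.

\begin{lem}\label{LemSiegel}
There is a polynomial $F$ in $\Phi$ of degree at most $(n+1)T$, with coefficients
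in $L$ of height $O(Tk_0)$, which vanishes identically on no component of $U$ and
satisfies $\ord\ge T$ on $A_0\times A_1$.
\end{lem}

\begin{proof}
On each component, choose $n$ algebraically independent coordinates of $\Phi$, and
take a polynomial of degree at most $T$ in each of them. There are $(T+1)^n$
unknowns and at most $\frac T2\cdot T^s\le T^n/2$ linear conditions. The system is
Galois-stable. By Proposition~\ref{PropHeight}, each condition has height
$O(Tk_0)$. Siegel's lemma \cite[\S2.9]{BG} gives a solution over $L$ of height
$O(Tk_0)$, with one coefficient equal to $1$. We combine these polynomials using the
characteristic functions of the components.
\end{proof}

The function $F$ is fixed from now on.

\subsection{One step}
Use exponential coordinates, relative to a real basis of $\Fh_\RR$, to identify a
neighbourhood of $1\in\bH(\CC)$ with $D(8)$. Scale the basis so that
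$D(8)^{-1}D(8)g\subseteq\Omega$. Let $Q=[-1,1]^d\subseteq\bH(\RR)$. Choose a
neighbourhood $\mathcal O$ of $1$ in $\bH(\CC)$ with $Q\mathcal O\subseteq D(2)$.

Let $k\ge k_0$, and let $R\subseteq A\subseteq J_e$ be the sets attached to $k$. Put
\[
\eps=k^{-5},\qquad\delta=k^{-20}.
\]
For a compact open set $C\subseteq J_{e'}$, let $\pr_t(C)$ be the proportion of the
$a\in R\times C$ with $\ord(a)\ge t$. We say that $a$ is \emph{$t$-small} if
\[
|F_\alpha([zg,a])|\le\exp(-Tk^9)\qquad\text{for all }z\in\mathcal O
\text{ and all }|\alpha|<t .
\]

\begin{prop}\label{PropStep}
Fix a compact open subgroup $J^1\subseteq J_{e'}$, an element $h\in H_{e'}$ and a
constant $c$. Assume that $k_0$ is large in terms of these data. Let $C=J^1j$ with
$|j|\le ck^3$, and let $t\le T$. Then:
\begin{enumerate}
\item[(i)] the proportion of $(t-\eps T)$-small elements of $R\times hC$ is at least
$\pr_t(C)-O(\eps)$;
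\item[(ii)] $\pr_{t-\eps T}(hC)\ge\pr_t(C)-O(\eps)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) We use the random variables of \S\ref{SubsectionEqui}. Partition $Q$ into cubes
$E$ of side $\delta$. Let $\cE$ be the event that
\[
\left|\frac{N_Q^1(1)}{\vol Q}-1\right|\le\eps,\qquad
\left|\frac{N_Q^h(1)}{\vol Q}-1\right|\le\eps,\qquad
N_E^1(1)\le2\vol E\ \text{ for every cube }E .
\]
By Lemma~\ref{LemEqui} and Chebyshev's inequality, $\cE$ fails with probability
$O(\delta^{-3d}k^{-r/q})$. By the choice of $r$, this is $O(\eps^2)$.

Put $\theta=N_Q^1(\mathbf 1_{\ord\ge t})/\vol Q$. Its expectation is $\pr_t(C)$, and
its $L^2$-norm is $O(1)$. By the Cauchy--Schwarz inequality, the complement of $\cE$
contributes $O(\eps)$ to the expectation. On $\cE$ we have $\theta\le1+\eps$. So the
event $\cE'=\cE\cap\{\theta\ge\eps\}$ satisfies
\begin{equation}\label{EqProb}
\Prob(\cE')\ge\pr_t(C)-O(\eps).
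\end{equation}

Take $(y,a)\in\cE'$ and $|\alpha|<t-\eps T$. Consider the holomorphic function
\[
f(z)=F_\alpha([y_\infty zg,\,y_fa])
\]
on $D(8)$. The terms of $\theta$ have total weight at least $\eps$, and each cube
carries weight $O(\delta^d)$. So the corresponding points
$z_0=(\gamma y_\infty)^{-1}$ meet $\gg\eps\delta^{-d}$ cubes. They therefore contain a
$\delta$-separated subset of cardinality $\gg\eps\delta^{-d}$. By \eqref{EqLeaf} and
\eqref{EqOrder}, $f$ vanishes to order at least $\eps T$ at each of them.

For one such point, \eqref{EqLeaf} gives $f(z)=F_\alpha([z_0^{-1}zg,a'])$ with
$a'\in\cA$. So Proposition~\ref{PropHeight}(ii) and Lemma~\ref{LemSiegel} give
$\log|f|\le O(Tk^3)$ on $D(8)$. By Lemma~\ref{LemSchwarz}, there is a constant $c'>0$
such that
\[
\sup_{D(2)}\log|f|\le O(Tk^3)-c'\eps^2T/\delta=O(Tk^3)-c'Tk^{10}\le-Tk^9 .
\]

Using \eqref{EqLeaf} again, we see that on $\cE'$ every element counted by
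$N_Q^h(1)$ is $(t-\eps T)$-small. Let $\mathbf 1_{\mathrm{sm}}$ be the indicator of
this property. Then $N_Q^h(\mathbf 1_{\mathrm{sm}})\ge(1-\eps)\vol Q$ on $\cE'$.
Taking expectations and using \eqref{EqProb} proves (i).

(ii) Let $a$ belong to the Galois-stable set $A\times\cG_{e'}hC$, and suppose that
$\ord(a)<t-\eps T$. Choose $|\alpha|<t-\eps T$ with $\beta=F_\alpha([g,a])\neq0$. This
number has height $O(Tk^3)$. By the product formula, the mean of
$\log^+|\sigma\beta|^{-1}$ over $\sigma\in\Gal(\oQ/L)$ is $O(Tk^3)$. So by
\eqref{EqGalois}, the $(t-\eps T)$-small elements form a proportion $O(k^{-6})$ of
the Galois orbit of $a$.

The relative measure of $R\times hC$ in $A\times\cG_{e'}hC$ is bounded below in terms
of $J^1$ and $h$ only. So the elements of $R\times hC$ which are $(t-\eps T)$-small
and have $\ord<t-\eps T$ form a proportion $O(k^{-6})$. Now (ii) follows from (i).
\end{proof}

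\subsection{Iteration}

\begin{prop}\label{PropMove}
Let $C$ and $C'$ be vertices of $J_{e'}^0\backslash J_{e'}$ at distance $O(k^3)$ from
$J^0_{e'}$, and let $t\le T$. If $k_0$ is large, then
\[
\pr_{t-O(T/k^2)}(C')\ge\pr_t(C)-O(1/k^2).
\]
\end{prop}

\begin{proof}
We drop the index $e'$. Join $C$ to $C'$ by a path of length $O(k^3)$ through $J^0$.
Along it we have $|j|=O(k^3)$. It suffices to cross each edge, from $J^0j$ to
$J^0hj$, with a loss of $O(\eps T)$ in the order and $O(\eps)$ in the proportion.

Put $J^1=J^0\cap h^{-1}J^0h$. Since $\Delta$ is dense in $J$, there are finite
partitions
\[
J^0=\coprod_i w_iJ^1,\qquad J^0h=\coprod_i w'_iJ^1,\qquad w_i,w'_i\in\Delta .
\]
Write each $w_i^{-1}$ and each $w'_i$ as a word in elements of $\cG$ and of $H$. These
words depend only on the generator $h$.

We pass from $w_iJ^1j$ to $J^1j$, and from $J^1j$ to $w_i'J^1j$, one letter at a
time. Each intermediate set has the form $(vJ^1v^{-1})vj$, with $v$ in a fixed finite
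set. A letter in $\cG$ does not change $\pr_t$, because $\ord$ is invariant under
$\cG_0\times\cG_1$. A letter in $H$ is covered by Proposition~\ref{PropStep}(ii), and
only finitely many data occur there. Finally, $\pr_t(J^0j)$ is the average of the
$\pr_t(w_iJ^1j)$, and $\pr_t(J^0hj)$ is the average of the $\pr_t(w_i'J^1j)$.
\end{proof}

\begin{cor}\label{CorSmall}
If $k_0$ is large enough, then for every $i\ge1$ at least half of the elements
$a\in A_i\times A_{i+1}$ satisfy
\[
\sup_{z\in\mathcal O}|F([zg,a])|\le\exp(-k_i^9).
\]
\end{cor}

\begin{proof}
Apply Proposition~\ref{PropMove} with $k=k_i$ and $R=R_i$. Average over the cosets
$C\subseteq A_{i-1}$ and $C'\subseteq A_{i+1}$. Replacing $R_i$ by $A_i$ changes
proportions by $O(1/k_i)$. So we pass from $A_{i-1}\times A_i$ to $A_i\times A_{i+1}$
with a loss of $O(T/k_i^2)$ in the order and $O(1/k_i)$ in the proportion.

We start from Lemma~\ref{LemSiegel}, and $\sum_i1/k_i=2/k_0$. Hence, for $k_0$ large,
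we have $\ord\ge T/2$ on at least three quarters of $A_i\times A_{i+1}$, for every
$i$. Now apply Proposition~\ref{PropStep}(i), with $h=1$ and $t=T/2$, to the cosets
in $A_{i+1}$, and take $\alpha=0$.
\end{proof}

\section{Proof of the analytic subgroup theorem}\label{SectionProof}
We fix $k_0$ as in Corollary~\ref{CorSmall}. Constants may now depend on $F$.

Put $H'=g^{-1}\bH(\CC)g$. Let $Y\subseteq U_\CC$ be the common zero locus of $F$ and
all its iterated derivatives along $\Lie H'$. This is the union of the $H'$-leaves
on which $F$ vanishes identically. It is Zariski closed and contains no component
of $U$. It is cut out by finitely many of these derivatives, say
$F^{(1)},\dots,F^{(m)}$.

\begin{lem}\label{LemClosure}
The smallest closed $\oQ$-subvariety of $U$ which contains $Y$ contains a Hecke
point.
\end{lem}

\begin{proof}
Suppose not. The set of Hecke points is Galois-stable. So there is a closed
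$L$-subvariety $Y'\supseteq Y$ which contains none of them. Cover
$U\smallsetminus Y'$ by finitely many affine open sets over $L$, and assign to each
Hecke point the first of these sets which contains it. This assignment is
Galois-invariant.

Let $a\in A_i\times A_{i+1}$. The affine coordinates are locally rational functions
of $\Phi$. So by Proposition~\ref{PropHeight}(i), their values at $[g,a]$ have height
$O(k_i)$. In each Galois orbit, all but a proportion $O(1/k_i)$ of the points
therefore have complex coordinates bounded by $\exp(k_i^2)$.

On each affine set, the $F^{(\nu)}$ generate the unit ideal over $\CC$. So at the
points just described,
\[
\max_\nu|F^{(\nu)}([g,a])|\ge\exp(-O(k_i^2)).
\]
On the other hand, by Corollary~\ref{CorSmall} and Cauchy's inequalities, this
maximum is $O(\exp(-k_i^9))$ on half of $A_i\times A_{i+1}$. This is a contradiction
for large $i$.
\end{proof}

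\begin{proof}[Proof of Theorem~\ref{ThmMain}]
By Lemma~\ref{LemClosure}, some irreducible component $Z$ of $Y$ has a Hecke point
$[g,a]$ in its $\oQ$-Zariski closure. The smallest special subvariety of $S$
containing the image of $Z$ is defined over $\oQ$, so it contains $[x,a]$. We may
therefore write it as the image of $X_\bM\times\{a\}$, where $x\in X_\bM$ and $\bM$ is
the generic Mumford--Tate group of $X_\bM$.

Choose $[g',a]\in Z$ such that $x'=g'o$ is a Hodge generic point of $X_\bM$. The
$H'$-leaf through this point lies in $Z$, so it is not Zariski dense in its
component of $U$. It projects to the germ at $x'$ of $g'g^{-1}\bH(\CC)x$. This germ
lies in $X_\bM$, which is the only branch of the special subvariety through $x'$. By
Lemma~\ref{LemAS}, it also lies in a proper weakly special subdomain.

So the smallest weakly special subdomain containing the germ is proper, is
contained in $X_\bM$, and passes through a Hodge generic point of $X_\bM$. It is
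therefore of the form $\bN(\RR)^+x'$, where $\bN$ is a connected semisimple normal
$\QQ$-subgroup of $\bM$ \cite{Mo}. Taking Zariski closures in $X^\vee$ gives
\[
g'g^{-1}\bH(\CC)x\subseteq\bN(\CC)x'\subsetneq X^\vee .
\]
Choose $b\in\bM(\RR)^+$ with $bx'=x$, and take $p=bg'g^{-1}$.
\end{proof}

\section{Consequences on transcendence}\label{SectionConsequences}
We apply Theorem~\ref{ThmMain} to two large subgroups: the diagonal of a product,
and the derived group of the centralizer of a Hodge cocharacter.

\subsection{The Hermite--Lindemann theorem}

\begin{proof}[Proof of Theorem~\ref{ThmHL}]
Suppose that $(g_x^{-1}g_y)_\sigma$ is algebraic, where $\sigma$ indexes a simple
factor of $\bG_\CC$. Consider the datum $(\bG\times\bG,X\times X)$ and the point
$(x,y)$, whose period is $(g_x,g_y)$. The proper subalgebra
\[
\Fw=\{(\xi,\eta)\in\Fg_\CC\oplus\Fg_\CC:\xi_\sigma=\eta_\sigma\}
\]
is arithmetic at $(x,y)$. It contains the Lie algebra of the diagonal subgroup $\bH$.
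This subgroup is large, because $\dim\bG$ exceeds twice the number of positive
roots of $\bG_\CC$. Let $\bN$ be given by Theorem~\ref{ThmMain}.

The orbit $\bH(\CC)(x,y)$ projects onto both factors $X^\vee$. Its dimension exceeds
$\dim X$, because $x$ and $y$ have different stabilizers. So $\bN(\CC)(x,y)$ has
these two properties as well.

The Lie algebra of each projection of $\bN_\RR$ is stable under the Cartan
involution at $x$ or $y$, and it surjects onto the tangent space. So it contains the
$(-1)$-eigenspace of that involution, and hence the non-compact factors of
$\Fg_\RR$. Since $\bG$ is $\QQ$-simple, both projections of $\bN$ are surjective. By
Goursat's lemma, $\bN$ is $\bG\times\bG$ or the graph of an automorphism. In the
first case its orbit is not proper. In the second case its orbit has dimension
$\dim X$. Both are contradictions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorHL}]
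We may assume that $\bG$ is $\QQ$-simple. For $\gamma\in\bG(\QQ)^+$, the point
$\gamma x$ is algebraic and has period $\gamma g_x$. So (ii) follows from
Theorem~\ref{ThmHL}. Taking $y=\gamma x\ne x$ in that theorem gives (i).

For (iii), let $\lambda\in\Fg$ be such that $\Ad(g_x^{-1})\lambda\in\Fg_{\oQ}$. These
two vectors are conjugate over $\CC$, hence over $\oQ$. So $g_x=cg_0$, where
$g_0\in\bG(\oQ)$ and $c\in\bG(\CC)$ centralizes $\lambda$. Let $\bG_\lambda$ be the
smallest algebraic subgroup whose Lie algebra contains $\lambda$. It is connected,
defined over $\QQ$, and centralized by $c$.

For $\gamma\in\bG_\lambda(\QQ)\cap\bG(\QQ)^+$ we get $g_x^{-1}\gamma g_x\in\bG(\oQ)$, and
hence $\gamma x=x$. These $\gamma$ are Zariski dense in $\bG_\lambda$. Therefore
$\lambda\in F^0_x\Fg_\CC$, which means that $\lambda$ is a Hodge class.
\end{proof}

\subsection{The characterization of special points}

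\begin{proof}[Proof of Theorem~\ref{ThmSchneider}]
Let $x$ be algebraic and defined over a CM field $E$. Since $E$ is stable under
complex conjugation, the Hodge decomposition at $x$ is defined over $E$. Hence so is
the Hodge cocharacter $\mu$.

Suppose that $x$ is not special. Replace $\bG$ by a $\QQ$-simple factor of
$\MT(x)^{\mathrm{ad}}$, and $x$ by its image. The hypotheses are preserved, and now
$\MT(x)=\bG$. Write $\bG=\Res_{F/\QQ}\bG_0$, with $F$ totally real and $\bG_0$
absolutely simple. If $\bG_0$ has type $A$, $B$ or $C$, then the datum is of abelian
type \cite{De}. In that case an algebraic point defined over $\oQ$ is special
\cite{Co,SW,UY}, which is a contradiction. So $\bG_0$ has type $D_m$ with $m\ge4$,
$E_6$ or $E_7$.

Embed $F$ in $\RR$ by a place at which the component $\mu_1$ of $\mu$ is non-trivial.
Enlarge $E$ so that it contains $F$. Then $F'=E\cap\RR$ is totally real. Let
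$\sigma_1$ be its given embedding in $\RR$. Since $\bar\mu_1=\mu_1^{-1}$, the derived
group $\bH_0$ of the centralizer of $\mu_1$ is defined over $F'$. The possibilities
are as follows.
\[
\begin{array}{c|c|c|c}
\bG_0&\bH_0&\dim\bH_0&\text{positive roots of }\bG_0\\ \hline
D_m&A_{m-1}&m^2-1&m(m-1)\\
D_m&D_{m-1}&(m-1)(2m-3)&m(m-1)\\
E_6&D_5&45&36\\
E_7&E_6&78&63
\end{array}
\]
In every case, $\bH=\Res_{F'/\QQ}\bH_0$ is a large subgroup of
$\bG'=\Res_{F'/\QQ}(\bG_0)_{F'}$.

The diagonal embedding $\bG\subseteq\bG'$ defines a connected Shimura datum
$(\bG',X')$, in which $x$ is an algebraic point. Let $\Fw\subsetneq\Lie\bG'_\CC$ be the
sum of $F^0_x$ in the factor $\sigma_1$ and of all the other factors. This subalgebra
is arithmetic at $x$, because $\Ad(g_x^{-1})F^0_x=\Lie P$. It contains $\Lie\bH$. Let
$\bM$, $\bN$ and $p$ be given by Theorem~\ref{ThmMain}.

We have $\bG\subseteq\bM\subseteq\bG'$. The $\Fg$-module $\Fg\otimes_FF'$ is isotypic,
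and $\operatorname{End}_\Fg(\Fg)=F$. So $\Lie\bM=\Fg\otimes_FF''$ for an $F$-subspace
$F''$ of $F'$ which contains $1$. As $\Lie\bM$ is closed under brackets, $F''$ is a
field. Thus $\bM=\Res_{F''/\QQ}(\bG_0)_{F''}$ is $\QQ$-simple. Hence either $\bN=1$, or
$\bN=\bM$ and $F''\ne F'$.

In the second case, on $\bN(\CC)x\subseteq\prod_{\sigma\colon F'\to\RR}X_\sigma^\vee$
each coordinate is equal to some other coordinate. But $p\bH(\CC)x$ is a product of
subvarieties of the $X_\sigma^\vee$. So in both cases $\bH(\CC)x$ is a point.

It follows that $\bH(\RR)^+$ centralizes the homomorphism $x\colon\mathbb S\to\bG'_\RR$.
As $\bH$ is defined over $\QQ$, it centralizes $\MT(x)=\bG$. But the centralizer of
$\bG$ in $\bG'$ is trivial. This contradiction proves the theorem.
\end{proof}

\end{document}
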